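\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}[section]
\newtheorem*{Th*}{Theorem}
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{De}[Th]{Definition}
\newtheorem*{De*}{Definition}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}^\infty}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\NK}{NK}
\DeclareMathOperator{\KH}{KH}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\GL}{GL}
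\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The Higher $K$-Groups and Nil-Groups of\\ Integral Group Rings of Groups of Square-Free Order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\textbf{Abstract}\end{center}
We compute the algebraic $K$-groups of the integral group ring of a group of prime order $p$ in all degrees, in terms of the $K$-theory of $\zz$ and $\zz[\zeta_p]$. More generally, let $G$ be a group of square-free order. In all degrees above twice the largest prime divisor of $|G|$ plus one, $K_n(\zz G)$ is the direct sum of the homotopy $K$-group $\KH_n(\zz G)$ and an explicit sum of truncated big Witt vectors indexed by conjugacy classes. We also determine the Bass Nil-groups of $\zz G$ in all degrees.

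The main step is an explicit reciprocity law. It evaluates the boundary map from the $K$-theory of a local cyclotomic field to the Witt vectors: in degree $2i+1$ this map is $(i-1)!$ times a valuation. In particular it vanishes exactly for $i>p$.

\section{Introduction}

The Farrell-Jones conjecture describes the $K$-theory of an arbitrary integral group ring by two kinds of building blocks: the groups $K_n(\zz G)$ for finite groups $G$, and the Nil-groups of these rings. Grunewald \cite{Gru} showed that the Nil-groups are torsion and deduced a formula for the rationalized source of the assembly map. An integral computation needs the building blocks themselves. Much is known for $n\le 2$ \cite{Ol}, and for $n\ge2$ the groups $K_n(\zz G)$ are finitely generated of known rank \cite{Ku}. But as far as we know, there is no non-trivial finite group for which $K_n(\zz G)$ has been determined for all $n$, even if the $K$-theory of number rings is regarded as known.

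The part of $K_n(\zz G)$ that comes from number rings is Weibel's homotopy $K$-theory $\KH_n(\zz G)$. The functor $\KH$ satisfies excision, is invariant under nilpotent extensions and agrees with $K$ on regular rings \cite{We2}. So if $\mathfrak M\supseteq\zz G$ is a maximal order and $I=|G|\mathfrak M$, there is an exact sequence
\[
\cdots\to\KH_n(\zz G)\to K_n(\mathfrak M)\oplus\KH_n(\zz G/I)\to\KH_n(\mathfrak M/I)\to\cdots
\]
in which the finite rings contribute sums of $K$-groups of finite fields. The problem is therefore to determine the map $K_n(\zz G)\to\KH_n(\zz G)$.

\begin{De*}
Fix a prime $p$. For integers $n\ge1$ and $i$, let $s(n,i)$ be the number of integers $r\ge0$ with $np^r\le i$. For a finite field $k$ of characteristic $p$ put
\[
\WW_i(k)=\bigoplus_{p\nmid n}W_{s(n,i)}(k),
\]
where $W_s(k)$ denotes the $p$-typical Witt vectors of length $s$.
\end{De*}

This is the additive group of big Witt vectors of length $i$. In particular $\WW_i(\ff_p)=\bigoplus_{p\nmid n}\zz/p^{s(n,i)}$ has order $p^i$.

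\subsection*{Groups of Prime Order}

Let $C_p$ be the group of order $p$, let $\zeta$ be a primitive $p$-th root of unity and let $\mathfrak p=(1-\zeta)$. Excision for $\zz[C_p]=\zz\times_{\ff_p}\zz[\zeta]$ gives
\[
\KH_n(\zz[C_p])=K_n(\zz)\oplus K_n(\zz[\zeta],\mathfrak p).
\]
The second summand is the relative group of $\zz[\zeta]\to\ff_p$. For $n\ge1$ it agrees with $K_n(\zz[\zeta])$ after localization at $p$.

\begin{Th*}
Let $p$ be a prime and $i\ge1$. Then
\[
K_{2i}(\zz[C_p])\cong K_{2i}(\zz)\oplus K_{2i}(\zz[\zeta],\mathfrak p)\oplus
\begin{cases}\WW_{i-1}(\ff_p)&\text{if } i\le p,\\ \WW_i(\ff_p)&\text{if } i>p.\end{cases}
\]
The map $K_{2i+1}(\zz[C_p])\to K_{2i+1}(\zz)\oplus K_{2i+1}(\zz[\zeta],\mathfrak p)$ is injective. It is bijective for $i>p$, and its image has index $p$ for $i\le p$.
\end{Th*}

If $p$ is an odd regular prime, the Witt vectors are the whole $p$-primary part of $K_{2i}(\zz[C_p])$. For $p=2$, inserting the $2$-primary $K$-groups of $\zz$ from \cite{RW} gives the following values of $\big(K_n(\zz[C_2])/K_n(\zz)\big)_{(2)}$:
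\begin{center}
\begin{tabular}{c|c|c|c|c|c|c|c}
$n=2$&$3$&$4$&$5$&$6$&$7$&$8$&$9$\\ \hline
$\zz/2$&$\zz/8$&$\zz/2$&$\zz_{(2)}$&$\zz/4\oplus\zz/2$&$\zz/16$&$\zz/8\oplus\zz/2$&$\zz_{(2)}\oplus\zz/2$
\end{tabular}
\end{center}

Part of the picture was known. Geisser and Hesselholt \cite{GH} expressed the difference between the $p$-adic $K$-groups of $\zz G$ and $\mathfrak M$ by topological cyclic homology. Hesselholt and Nikolaus \cite{HN} described $\TC(\zz[C_p])$ as an extension of homotopy orbit spectra. Land and Tamme \cite{LT1,LT2} showed that the failure of excision for $\zz[C_p]$ is measured by the $K$-theory of the ring spectrum $\tau_{\ge0}\zz^{tC_p}$. This ring spectrum is $\THH(\ff_p)$ \cite{NS}, and Bay\i nd\i r and Moulinos \cite{BM} computed its $K$-groups. The exact sequence
\[
0\to K_{2i+1}\to\KH_{2i+1}\xrightarrow{\partial}\WW_i(\ff_p)\to K_{2i}\to\KH_{2i}\to0
\]
for $\zz[C_p]$ follows from these papers. What is new for $C_p$ is the determination of $\partial$ and the solution of the extension problem.

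\subsection*{Groups of Square-Free Order}

We write $p\,\|\,|G|$ if $p$ divides $|G|$ and $p^2$ does not. Centralizers are denoted by $Z_G$ and normalizers by $N_G$.

\begin{De*}
Let $p\,\|\,|G|$. Let $\cC_p(G)$ be the set of conjugacy classes $(h)$ of elements of order prime to $p$ such that $p$ divides $|Z_Gh|$. For such an $h$ choose a subgroup $P\subseteq Z_Gh$ of order $p$ and put $e_p(h)=[N_{Z_Gh}P:Z_{Z_Gh}P]$. This number divides $p-1$. Define
\[
\cW_i(G,p)=\bigoplus_{(h)\in\cC_p(G)}\WW_{\lfloor i/e_p(h)\rfloor}(\ff_p).
\]
\end{De*}

\begin{Th*}
Let $G$ be a group of square-free order and let $i\ge1$ be larger than every prime divisor of $|G|$. Then $K_{2i+1}(\zz G)\cong\KH_{2i+1}(\zz G)$ and
\[
K_{2i}(\zz G)\cong\KH_{2i}(\zz G)\oplus\bigoplus_{p\mid|G|}\cW_i(G,p).
\]
\end{Th*}

We prove this one prime at a time, so we obtain the localization of $K_n(\zz G)$ at $p$ for every finite group with $p\,\|\,|G|$ and every $n\ge2p+2$ (Theorem~\ref{main}). If the Sylow $p$-subgroup is its own centralizer, the computation covers all degrees (Theorem~\ref{self}). This applies to the symmetric group $S_p$, and to both primes for a non-abelian group of order $pq$. For other groups and $i\le p$ we show only that the image of $\partial$ is elementary abelian. We do not treat primes whose square divides $|G|$.

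\subsection*{A Reciprocity Law}

Let $F_0=W(k)[1/p]$ and $F_n=F_0(\mu_{p^n})$. A norm-compatible sequence $x=(x_n)$ in the $p$-completions of the groups $F_n^\times$ has a valuation $v(x)\in\zz_p$. Soul\'e \cite{So} associated to it elements $x(i)\in K_{2i+1}(F_1;\zz_p)$. We denote by $\ep_i\in\WW_i(k)$ a certain generator of the kernel of the truncation $\WW_i(\ff_p)\to\WW_{i-1}(\ff_p)$. It has order $p$.

\begin{Th*}
Up to a unit, the boundary map $K_{2i+1}(F_1;\zz_p)\to\WW_i(k)$ of the ring $W(k)[C_p]$ satisfies
\[
x(i)\mapsto v(x)\cdot(i-1)!\cdot\ep_i .
\]
Its image is generated by $(i-1)!\cdot\ep_i$.
\end{Th*}

For fixed $x$, the elements $x(i)$ come from one map of spectra with source $\Sigma\CP_+$. A homotopical form of Soul\'e's construction was already used in \cite{BHM}. The target of the boundary map is an Eilenberg-MacLane spectrum, so the value on $x(i)$ is divisible by $i!$. This almost kills $\WW_i(k)$. What survives is determined by the restriction to $BC_p$, where it is the total Chern class of a line bundle.

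\subsection*{Nil-Groups and the Relative Assembly Map}

For the group $G\times\zz$, the cokernel of the relative assembly map from finite to virtually cyclic subgroups consists of two copies of $\NK_n(\zz G)$. In \cite{Gru} this group is called $\operatorname{Nil}_{n-1}(\zz G)$.

\begin{Th*}
Let $p\,\|\,|G|$ and let $e$ be the minimum of the numbers $e_p(h)$. For $n\in\zz$ let $s$ be the number of integers $r\ge0$ with $2ep^r\le n$. Then the $p$-primary part of $\NK_n(\zz G)$ is a countably infinite direct sum of copies of
\[
\zz/p\oplus\zz/p^2\oplus\cdots\oplus\zz/p^s .
\]
\end{Th*}

For groups of square-free order this determines all Bass Nil-groups. Their vanishing for $n\le1$ is due to Harmon \cite{Ha}. Lafont, Prassidis and Wang \cite{LPW} proved that a countable Bass Nil-group of finite exponent is an infinite sum of copies of some finite group. For recent work on Nil-groups of general finite groups see \cite{CMPT}. The case $G=C_p$ can also be deduced from \cite{LT2} and Hesselholt's computation for the coordinate axes \cite{He}.

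\section{Singularity Categories and Homotopy $K$-Theory}

In this section we compute the homotopy groups of the fiber of $K(\zz G)\to\KH(\zz G)$ at a prime $p\,\|\,|G|$. We first pass to singularity categories. Then we treat the group $C_p$, and finally we reduce the general case to the centralizer of a Sylow subgroup.

Throughout, $K$ is non-connective $K$-theory of small stable $\infty$-categories. It sends Verdier quotients to cofiber sequences and is invariant under idempotent completion \cite{BGT}. We write $X^\wedge$ for the $p$-completion of a spectrum, $K_n(-;\zz_p)$ for $\pi_nK(-)^\wedge$, and $\TT$ for the circle group. Pointed spaces are identified with their suspension spectra.

\subsection{Passage to the Singularity Category}

\begin{De}[$\Phi$ and $\NK$]
For a $\zz$-linear stable category $\cC$ put $\cC[t_1,\dots,t_r]=\cC\otimes_\zz\Perf(\zz[t_1,\dots,t_r])$ and $\KH(\cC)=|K(\cC[\Delta^\bullet])|$. Let $\Phi(\cC)$ be the fiber of $K(\cC)\to\KH(\cC)$ and let $\NK(\cC)$ be the cofiber of $K(\cC)\to K(\cC[t])$. For a ring we take $\cC$ to be its category of perfect complexes.
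\end{De}

We treat the two functors together and let $\Psi$ stand for either $\Phi$ or $\NK$.

\begin{Le}\label{local}
For a finite group $G$ we have $\Psi(\zz G)_{(p)}\simeq\Psi(\zz_pG)$.
\end{Le}

\begin{proof}
For a ring $A$ that is torsion free over $\zz$ one has $\NK_q(A)_{(p)}\cong\NK_q(A_{(p)})$ for all $q\in\zz$ \cite{We1,Gru}. Let $A=\zz G[t_1,\dots,t_r]$. The rings $A_{(p)}$ and $A\otimes\zz_p$ have equivalent categories of $p$-power torsion perfect complexes, and both become regular when $p$ is inverted. So they have the same groups $\NK_q$.

The iterated Nil-groups $N^{r+1}K_q(\zz G)$ are natural summands of $\NK_q(A)$. Hence $N^rK_q(\zz G)_{(p)}\cong N^rK_q(\zz_pG)$ for all $r\ge1$. These groups form the first page of the skeleton spectral sequence for $\Phi$.
\end{proof}

If $p\nmid|G|$, then $\zz_pG$ is regular and both sides vanish. So the homotopy groups of $\Psi(\zz G)$ are torsion and are the sums of their $p$-primary parts for $p$ dividing $|G|$.

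\begin{De}[Singularity category]
Let $\La$ be $\zz$ or $W(k)$ for a finite field $k$. Let $\cD(\La G)=\Fun(BG,\Perf(\La))$. This is the bounded derived category of finitely generated $\La G$-modules. The \emph{singularity category} $\cS(\La G)$ is the idempotent completion of $\cD(\La G)/\Perf(\La G)$.
\end{De}

We obtain a fiber sequence
\begin{equation}\label{fib}
K(\La G)\to K(\cD(\La G))\xrightarrow{\ \sigma\ }K(\cS(\La G)).
\end{equation}

\begin{Le}\label{sing}
The boundary map of \eqref{fib} induces $\Sigma^{-1}\Psi(\cS(\La G))\simeq\Psi(\La G)$.
\end{Le}

\begin{proof}
Let $T$ be a finite set of variables. By flat base change, $\cD(\La G)[T]$ is a thick subcategory of the bounded derived category of finitely generated $\La G[T]$-modules. We claim that it is the whole category.

It contains every finitely generated $B[T]$-module, where $B$ is a maximal order $\mathfrak M\supseteq\La G$ or a finite semisimple quotient of $\La G$, because $B[T]$ is regular. By filtering, it contains every finitely generated module that is killed by a non-zero integer. For an arbitrary finitely generated module $M$, the kernel and cokernel of $M\to M\otimes_{\La G}\mathfrak M$ are of this kind. This proves the claim.

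So $K(\cD(\La G)[T])$ is the $G$-theory of the noetherian ring $\La G[T]$. It vanishes in negative degrees \cite{Sch} and does not depend on $T$ \cite{Qu}. Hence $\Psi(\cD(\La G))=0$.
\end{proof}

\subsection{The Group of Order $p$}

Let $c\in H^2(BC_p;\zz)$ be the first Chern class of $C_p\subset\TT$. The Tate construction $R=\zz^{tC_p}$ is an $E_\infty$-ring with $\pi_*R=\ff_p[u^{\pm1}]$, where $u=c^{-1}$ has degree $2$. For an $\ff_p$-algebra $A$, let $A[u]$ be the tensor product of $A$ with the free $E_1$-$\ff_p$-algebra on a generator $u$ of degree $2$.

\begin{Le}\label{formal}
There is an equivalence of $E_1$-rings $\tau_{\ge0}R\simeq\ff_p[u]$ under which $\operatorname{Aut}(C_p)$ acts by the $\ff_p$-algebra automorphisms $u\mapsto\lambda u$, $\lambda\in\ff_p^\times$. For a finite field $k$ of characteristic $p$ and a finite group $H$ of order prime to $p$ we have
\[
\cS(W(k)[C_p])\simeq\Perf(k[u^{\pm1}]),\qquad\cS(\zz_p[C_p\times H])\simeq\Perf(\ff_pH[u^{\pm1}]),
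\]
naturally in $k$ and in automorphisms of $H$. Moreover $\cS(\zz[C_p])\simeq\cS(\zz_p[C_p])$.
\end{Le}

\begin{proof}
By the Hopkins-Mahowald theorem, an $E_2$-ring with $p=0$ in $\pi_0$ receives an $E_2$-map from $\ff_p$ \cite[Theorem 4.18]{MNN}. Apply this to $R^{h\operatorname{Aut}(C_p)}$, whose $\pi_0$ is $\ff_p$. It makes $R$ an $E_1$-$\ff_p$-algebra with an $\ff_p$-linear action of $\operatorname{Aut}(C_p)$. The map from the free algebra defined by $u$ is an equivalence onto $\tau_{\ge0}R$. An algebra map out of a free algebra is determined up to homotopy by the image of the generator.

Every finitely generated $\La[C_p]$-module is an extension of modules over the regular rings $\La$ and $\La[\zeta]$. Since $\La[\zeta]$ is the quotient of $\La[C_p]$ by the norm element, $\La[\zeta]\simeq\Sigma\La$ in $\cS(\La[C_p])$. So $\La$ generates this category. Its endomorphism ring is $\La^{tC_p}=R\otimes_\zz\La$. For $\La=W(k)$ this is the smash product of $R$ with the spherical Witt vectors of $k$ \cite[Example 5.2.7]{Lu}, hence it is $R\otimes_{\ff_p}k$. In the same way $\zz_pH$ generates $\cS(\zz_p[C_p\times H])$, with endomorphism ring $R\wedge H_+=R\otimes_{\ff_p}\ff_pH$.
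\end{proof}

This $\ff_p$-algebra structure is not compatible with the $\zz$-algebra structure of $R$. We always form $\KH$ with respect to the latter. Adjoining polynomial variables does not depend on this choice, since it is the smash product with $\mathbb N^r_+$. Let $\widetilde K(k[u])$ be the fiber of $K(k[u])\to K(k)$.

\begin{Le}\label{invert}
There is a fiber sequence $K(k)\to K(k[u])\to K(k[u^{\pm1}])$ whose first map is zero on $\pi_0$. Furthermore
\[
\Phi(k[u^{\pm1}])\simeq\widetilde K(k[u]),\qquad\NK(k[u^{\pm1}])\simeq\NK(k[u]).
\]
\end{Le}

\begin{proof}
Let $T$ be a finite set of variables. The kernel of $\Perf(k[u][T])\to\Perf(k[u^{\pm1}][T])$ is generated by the cone $k[T]$ of $u$. As $k[T]$ is regular, the kernel consists of the modules whose total homotopy is finitely generated over $k[T]$. It has a bounded $t$-structure whose heart is the category of finitely generated $k[T]$-modules.

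A stable category with a bounded $t$-structure and a noetherian heart has the $K$-theory of its heart \cite{Bar,AGH}. So the $K$-theory of the kernel is $K(k)$, independently of $T$. This gives the fiber sequence and $\Psi(k[u])\simeq\Psi(k[u^{\pm1}])$. The cone of $u\colon\Sigma^2k[u]\to k[u]$ has class zero in $K_0$. Finally, $\KH$ of a connective $\zz$-algebra depends only on $\pi_0$ \cite[Proposition 3.14]{LT1}, so $\KH(k[u])\simeq K(k)$.
\end{proof}

\subsection{The $K$-Theory of $k[u]$}

\begin{De}[$\ep_i$]
For $i\ge1$ let $\ep_i\in\widetilde K_{2i+1}(k[u])$ be the image of $u^i\in\pi_{2i}k[u]=\pi_{2i}\GL_1(k[u])$ under the map $\GL_1(k[u])\to\Omega^{\infty+1}K(k[u])$.
\end{De}

Part 1 of the next proposition is the theorem of Bay\i nd\i r and Moulinos \cite{BM}. We go through the computation, by the method of Speirs \cite{Sp}, because we need the other parts. Let $\omega\colon\ff_p^\times\to\zz_p^\times$ be the Teichm\"uller character.

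\begin{Pro}\label{tc}
Let $k$ be a finite field of characteristic $p$ and let $i\in\zz$.
\begin{enumerate}
\item We have $\widetilde K_{2i}(k[u])=0$ and $\widetilde K_{2i+1}(k[u])\cong\bigoplus_{p\nmid n}W_{s(n,i)}(k)=\WW_i(k)$.
\item For $q=2i+1$ and $q=2i+2$ we have $\NK_q(k[u])\cong\bigoplus_{(n,a)}W_{s(n,i)}(k)$. The sum runs over all pairs of positive integers that are not both divisible by $p$.
\item These isomorphisms are natural in $k$. The automorphism $u\mapsto\lambda u$ acts on the summands with index $n$ or $(n,a)$ by $\omega(\lambda)^n$.
\item If $i=np^{s-1}$ with $p\nmid n$, then $\ep_i$ generates the subgroup $p^{s-1}W_s(\ff_p)$ of the $n$-th summand.
\end{enumerate}
\end{Pro}

\begin{proof}
The fiber of $K(k[u][t])\to K(k[t])$ is $\widetilde K(k[u])\vee\NK(k[u])$. It agrees with the corresponding fiber for $\TC$ \cite{DGM}. For a bounded below $p$-complete cyclotomic spectrum $X$, the spectrum $\TC(X)$ is the fiber of $\varphi-\operatorname{can}\colon X^{h\TT}\to X^{t\TT}$ \cite{NS}.

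The ring $k[u][t]$ is the smash product of $k$ with the free $E_1$-rings on $S^2$ and on $S^0$. So its $\THH$ relative to $k[t]$ splits, according to the degrees $n\ge1$ in $u$ and $a\ge0$ in $t$, into the summands
\[
X(n,a)=\THH(k)\wedge(\TT_+\wedge_{C_n}S^{2n})\wedge(\TT/C_a)_+ .
\]
Here $C_0=\TT$. The $C_n$-action on $S^{2n}=(S^2)^{\wedge n}$ extends to a complex representation $V$ of $\TT$. Put $d=\gcd(n,a)$. Then
\[
X(n,a)\simeq\THH(k)\wedge S^V\wedge(\TT/C_d)_+\wedge Y_+,
\]
where $Y$ is a point if $a=0$ and a circle with trivial action otherwise. The Thom isomorphism gives
\begin{equation}\label{fixed}
X(n,a)^{h\TT}\simeq\Sigma^{2n+1}\THH(k)^{hC_d}\wedge Y_+,
\end{equation}
and similarly for the Tate constructions.

We use the following facts from \cite[Section IV.4]{NS}, extended from $\ff_p$ to $k$ by \'etale base change. Let $p^r$ be the exact power of $p$ dividing $d$. The homotopy groups of $\THH(k)^{hC_d}$ and $\THH(k)^{tC_d}$ vanish in odd degrees. In even degrees $\ge0$ they are $W_{r+1}(k)$ and $W_r(k)$ respectively, and in degree $0$ the map $\operatorname{can}$ is the projection. The Frobenius $\varphi_k\colon\THH(k)\to\THH(k)^{tC_p}$ is a connective cover, so its fiber is concentrated in degrees $\le-3$.

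The Frobenius $X(n,a)\to X(pn,pa)^{tC_p}$ is identified with $\varphi_k\wedge\operatorname{id}$, since the finite complex in $X(n,a)$ is the $C_p$-fixed set of the one in $X(pn,pa)$. Hence
\[
\varphi\colon\pi_qX(n,a)^{h\TT}\to\pi_qX(pn,pa)^{t\TT}
\]
is bijective for $q\ge2n+1$. The fiber of $\operatorname{can}$ is $\Sigma X(n,a)_{h\TT}$, so $\operatorname{can}$ is bijective for $q\le2n$.

The spectrum $X(n,a)$ is $2n$-connective, so in a given range of degrees we may discard the summands with large $n$. What remains is a finite extension of cyclotomic spectra with zero Frobenius. On these, $\TC$ is $\Sigma(-)_{h\TT}$ and commutes with sums. So $\pi_q\TC$ is a direct sum over the pairs $(n,a)$ with $p\nmid\gcd(n,a)$. The summand for $(n,a)$ is computed by
\[
\varphi-\operatorname{can}\colon\prod_{r\ge0}A_r\to\prod_{r\ge0}B_r,
\]
where $A_r=\pi_qX(p^rn,p^ra)^{h\TT}$ and $B_r=\pi_qX(p^rn,p^ra)^{t\TT}$. Note that $B_0=0$.

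Let $q$ be $2i+1$ or $2i+2$, and let $s=s(n,i)$. Then $\varphi\colon A_r\to B_{r+1}$ is bijective for $r<s$, and $\operatorname{can}\colon A_r\to B_r$ is bijective for $r\ge s$. Therefore $\varphi-\operatorname{can}$ is surjective. Its kernel is zero if $s=0$, and otherwise it projects isomorphically onto $A_{s-1}$. Now \eqref{fixed} gives 1, 2 and the naturality in $k$.

The automorphism $u\mapsto\lambda u$ is induced by a self-map of $S^2$. It preserves the splitting and acts on $\pi_*X(p^rn,p^ra)$ by $\lambda^n$. By the homotopy fixed point spectral sequence it acts by $\lambda^n$ on the quotients of a filtration of the finite group $A_{s-1}$. Its order on $K$-groups divides $p-1$, so it acts by $\omega(\lambda)^n$. This proves 3.

For 4 we may assume $k=\ff_p$. Let $X_{\ge i}$ be the sum of the $X(m,0)$ with $m\ge i$. The computation above shows that $\pi_{2i+1}\TC(X_{\ge i})$ maps isomorphically onto the kernel of $\operatorname{can}\colon A_{s-1}\to B_{s-1}$ in the $n$-th summand. This kernel is $p^{s-1}W_s(\ff_p)$.

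Let $X'$ be the fiber of $\THH(k[u])\to\THH(k[u]/u^i)$. It is concentrated in $u$-degrees $\ge i$, so it maps to $X_{\ge i}$. Both spectra are $2i$-connective, with $\pi_{2i}$ of order $p$ generated by $u^i$. Filtering by $u$-degree, we see that $\pi_{2i+1}\TC(X')\to\pi_{2i+1}\TC(X_{\ge i})$ is bijective. The source is the lowest relative $K$-group of $k[u]\to k[u]/u^i$, which is generated by the image of $\pi_{2i}\GL_1(k[u])$ \cite[Proposition 1.2]{Wa}.
\end{proof}

\subsection{Reduction to the Centralizer}

Let $p\,\|\,|G|$. Choose a Sylow $p$-subgroup $P$ and put $N=N_GP$ and $Z=Z_GP$. By the Schur-Zassenhaus theorem $N=P\rtimes H'$ and $Z=P\times H$, where $H\subseteq H'$ have order prime to $p$. Let $\chi\colon N\to\zz_p^\times$ be the Teichm\"uller lift of the action of $N$ on $P$. Its kernel is $Z$.

\begin{Le}\label{cent}
Restriction induces an isomorphism $\pi_n\Psi(\zz_pG)\cong\big(\pi_n\Psi(\zz_pZ)\big)^{N}$. On $\pi_n\Psi(\zz_pZ)$ the composite $\res\circ\ind$ is the sum of the conjugations by the elements of $N/Z$.
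\end{Le}

\begin{proof}
By Lemma~\ref{sing} we may work with singularity categories. They vanish for groups of order prime to $p$, and $N\cap gNg^{-1}$ is such a group for $g\notin N$. So the double coset formula gives $\res^G_N\circ\ind_N^G\simeq\operatorname{id}$ on $\cS(\zz_pN)$. The module $\zz_p[G/N]$ is the sum of $\zz_p$ and a projective module, because $P$ acts freely on all cosets but one. Hence also $\ind_N^G\circ\res^G_N\simeq\operatorname{id}$. This is the Green correspondence, and it allows us to assume $G=N$.

The formula for $\res\circ\ind$ is now the double coset formula. The functor $\ind\circ\res$ is the tensor product with $\zz_p[N/Z]$, which is a sum of powers of $\chi$. The augmentation ideal of the projective module $\zz_p[N/H']=\zz_pP$ is generated by an $H'$-eigenvector with character $\chi$. This yields an exact sequence
\[
0\to\chi\to\zz_pP\otimes\chi\to\zz_pP\to\zz_p\to0 .
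\]
So tensoring with $\chi$ is the functor $\Sigma^{-2}$ on $\cS(\zz_pN)$, and it induces the identity on $\Psi$. Thus $\ind\circ\res$ is multiplication by $[N:Z]$. This number is invertible on our groups, which are $p$-local by Lemma~\ref{local}.
\end{proof}

\begin{Pro}\label{phi}
Let $p\,\|\,|G|$ and $i\in\zz$. Then $\pi_{2i+1}\Phi(\zz G)_{(p)}=0$ and $\pi_{2i}\Phi(\zz G)_{(p)}\cong\cW_i(G,p)$. For $q=2i$ and $q=2i+1$ we have
\[
\NK_q(\zz G)_{(p)}\cong\bigoplus_{(h)\in\cC_p(G)}\ \bigoplus_{(n,a)}\zz/p^{s(n,i)},
\]
where $n$ and $a$ are positive, not both divisible by $p$, and $e_p(h)$ divides $n$.
\end{Pro}

\begin{proof}
Write $\ff_pH$ as a product of matrix rings over finite fields $k_j$. By Lemmas~\ref{sing}, \ref{formal} and \ref{invert}, Proposition~\ref{tc} and Morita invariance, $\pi_*\Psi(\zz_pZ)$ is a sum of groups
\[
\prod_jW_{s(n,i)}(k_j).
\]
They are indexed as in Proposition~\ref{tc} and lie one degree lower. The group $N$ acts through its action on the center $\prod_jk_j$ of $\ff_pH$, multiplied by $\chi^{\pm n}$. The sign plays no role.

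The ring $\prod_jW_s(k_j)$ is the center of $(\zz/p^s)H$. As an $N$-module it is the permutation module on the conjugacy classes of $H$. So the $N$-orbit of the class of $h$ contributes $\zz/p^s$ to the invariants if $\chi^n$ is trivial on $Z_Nh$, and nothing otherwise. This condition says that $e_p(h)$ divides $n$. By Sylow's theorem, applied in $G$ and in $Z_Gh$, the $N$-conjugacy classes in $H$ correspond bijectively to $\cC_p(G)$.

Finally, for $e$ prime to $p$ we have $s(em,i)=s(m,\lfloor i/e\rfloor)$. So the sum of the groups $\zz/p^{s(n,i)}$ over the multiples $n$ of $e$ that are prime to $p$ is $\WW_{\lfloor i/e\rfloor}(\ff_p)$. Lemmas~\ref{local} and \ref{cent} finish the proof.
\end{proof}

\section{A Reciprocity Law}

In this section we determine the map $\sigma$ of \eqref{fib} for the ring $W(k)[C_p]$. First we realize Soul\'e elements by maps from $\Sigma\CP_+$. Next we compute the action of $BC_p$ on $K_1$ of the singularity category. Comparing the two gives the reciprocity law. In the last part we use unramified extensions to solve the extension problem.

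Let $k$ be a finite field of characteristic $p$, let $\La=W(k)$ and let $F_n=\La[1/p](\mu_{p^n})$. Choose generators $\zeta_n$ of $\mu_{p^n}$ with $\zeta_{n+1}^p=\zeta_n$, and use them to identify $\mu_{p^n}$ with $C_{p^n}\subset\TT$. We write $\widehat F_n^\times=K_1(F_n;\zz_p)$ for the $p$-completion of $F_n^\times$ and $v\colon\widehat F_n^\times\to\zz_p$ for the normalized valuation. Put
\[
\bG_n=K(\cD(\La[C_{p^n}]))^\wedge,\qquad\bE=K(\cS(\La[C_p]))^\wedge=K(k[u^{\pm1}])^\wedge .
\]

The spectrum $K(k)^\wedge$ is the Eilenberg-MacLane spectrum $H\zz_p$. This has three consequences.
\begin{enumerate}
\item[(a)] By Lemma~\ref{invert} and Proposition~\ref{tc} we have $\pi_1\bE\cong\zz_p$. For $i\ge1$ we have $\pi_{2i}\bE=0$ and $\pi_{2i+1}\bE=\pi_{2i+1}\Phi(\cS(\La[C_p]))=\WW_i(k)$.
\item[(b)] The spectrum $\bE$ is a module over $K(\ff_p)^\wedge$, hence over $H\zz$.
\item[(c)] We have $F_0[C_{p^n}]=F_0\times\cdots\times F_n$. Localization and d\'evissage give $\pi_q\bG_n=\prod_{j=0}^nK_q(F_j;\zz_p)$ for $q\ge2$. They identify $\pi_1\bG_n$ with the group of tuples in $\prod_j\widehat F_j^\times$ whose valuations add up to zero.
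\end{enumerate}

\subsection{Soul\'e Elements}

Let $F$ be a finite extension of $\mathbb Q_p$ and $i\ge1$. There are isomorphisms
\[
K_{2i+1}(F;\zz_p)\cong H^1(F,\zz_p(i+1)),\qquad K_{2i}(F;\zz_p)\cong H^2(F,\zz_p(i+1)),
\]
and the first one also holds with coefficients $\zz/p^n$. See \cite{HM} for odd $p$ and \cite{RW} for $p=2$. Under these isomorphisms transfer corresponds to corestriction. If $n$ is large and $F$ contains $\zeta_n$, then multiplication by the Bott element $\beta_n\in\pi_2(BC_{p^n};\zz/p^n)$ corresponds to the cup product with $\zeta_n$ \cite{DF}.

\begin{De}[Soul\'e elements]
Let $\mathcal X$ be the inverse limit of the groups $\widehat F_n^\times$, $n\ge1$, under the norm maps. The extensions $F_n/F_0$ are totally ramified, so for $x=(x_n)\in\mathcal X$ the number $v(x)=v(x_n)$ does not depend on $n$. For $i\ge1$ put
\[
x(i)=\big(\tr_{F_n/F_1}(x_n\cdot\beta_n^i)\big)_{n\gg0}\in\varprojlim_nK_{2i+1}(F_1;\zz/p^n)=K_{2i+1}(F_1;\zz_p).
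\]
\end{De}

For a finite extension $k'/k$ we mark the corresponding objects with a prime.

\begin{Le}\label{iwasawa}
Let $i\ge1$ and let $k'/k$ be finite.
\begin{enumerate}
\item The group $\pi_{2i}\bG_1$ is finite, and the transfer $\pi_{2i}\bG_1'\to\pi_{2i}\bG_1$ is bijective.
\item The cokernel $\Delta$ of the map $\mathcal X\to K_{2i+1}(F_1;\zz_p)$, $x\mapsto x(i)$, is zero for odd $p$ and is killed by $2$ for $p=2$. The transfer $\Delta'\to\Delta$ is bijective.
\end{enumerate}
The group $\Gal(k'/k)$ acts trivially on $\pi_{2i}\bG'_1$ and on $\Delta'$.
\end{Le}

\begin{proof}
By local duality, $H^2(F,\zz_p(i+1))$ is the group of Galois coinvariants of $\zz_p(i)$, and corestriction is the projection. The cyclotomic character has the same open image for $F_j$ and for $F_j'$. This proves 1.

Let $\Gamma$ be the Galois group of $\bigcup_nF_n$ over $F_1$. It is $1+p\zz_p$ for odd $p$ and $\zz_2^\times$ for $p=2$. Put $H^b_{\mathrm{Iw}}=\varprojlim_nH^b(F_n,\zz_p(i+1))$. We have $H^1_{\mathrm{Iw}}=\mathcal X\otimes\zz_p(i)$ and $H^2_{\mathrm{Iw}}=\zz_p(i)$, and the other groups vanish. The descent spectral sequence
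\[
H_a(\Gamma,H^b_{\mathrm{Iw}})\Rightarrow H^{b-a}(F_1,\zz_p(i+1))
\]
of \cite[Section 8.4]{Ne} has the edge map $x\mapsto x(i)$. So $\Delta\cong H_1(\Gamma,\zz_p(i))$, compatibly with corestriction along $k'/k$. This group is zero for odd $p$. For $p=2$ it is $H_1(\{\pm1\},\zz_2(i)/(5^i-1))$, which is killed by $2$. This proves 2.

The last assertion follows because $\tr\circ\tau=\tr$ for $\tau\in\Gal(k'/k)$.
\end{proof}

Let $A$ be a finite abelian group. Pulling back along the multiplication $\mu\colon BA\times BA\to BA$ defines a functor
\[
\mu^*\colon\cD(\La A)\to\Fun(BA,\cD(\La A)),
\]
and hence an \emph{action map} $BA_+\wedge K(\cD(\La A))\to K(\cD(\La A))$. It commutes with restriction to subgroups and descends to $\cS(\La A)$. For $A=C_{p^n}$, the action on the factor $K(F_0)$ of $K(F_0A)$ is trivial. On the factor $K(F_n)$ it is multiplication by means of $BC_{p^n}\to B\GL_1(F_n)$.

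Let $\beta\in\pi_2(\CP_+)$ be the class of the $2$-cell. Its power $\beta^i$ in the Pontryagin ring has Hurewicz image $i!\,\gamma_i$, where $\gamma_i$ generates $H_{2i}(\CP;\zz)$.

\begin{Le}\label{soule}
For $x\in\mathcal X$ there is a map $a_x\colon\Sigma\CP_+\to\bG_1$ with the following properties.
\begin{enumerate}
\item Its restriction to $\Sigma BC_{p+}$ is the action on $(p^{-v(x)},x_1)\in\pi_1\bG_1$.
\item We have $a_x(\beta^i)=(0,x(i))\in\pi_{2i+1}\bG_1$ for all $i\ge1$.
\end{enumerate}
\end{Le}

\begin{proof}
By (c), the tuple $\tilde x_n=(p^{-v(x)},1,\dots,1,x_n)$ is an element of $\pi_1\bG_n$. For $n\ge2$, restriction to $C_{p^{n-1}}$ is the identity on the factor $F_0$ and the norm on the factor $F_n$. So it sends $\tilde x_n$ to $\tilde x_{n-1}$.

Acting on $\tilde x_n$ and restricting to $C_p$ gives compatible homotopy classes $a_n\colon\Sigma BC_{p^n+}\to\bG_1$. By the Milnor sequence they extend to the colimit over $n$. This colimit has the same $p$-completion as $\Sigma\CP_+$, and $\bG_1$ is $p$-complete. So we obtain a map $a_x$ that extends all $a_n$. It has property 1.

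Modulo $p^n$ the class $\beta^i$ is the image of $\beta_n^i$. By the description of the action on the factors $F_0$ and $F_n$ we have $a_n(\beta_n^i)=(0,\tr_{F_n/F_1}(x_n\beta_n^i))$. This proves 2.
\end{proof}

\subsection{The Total Chern Class}

Let $B$ be a space. A unit $f$ of the ring $k[u^{\pm1}]^0(B)$ is a homotopy class $B\to\GL_1(k[u^{\pm1}])$. So it defines a map $[f]\colon\Sigma B_+\to\bE$, and $[fg]=[f]+[g]$. Let $y\in H^2(\CP;\zz)$ be the generator that restricts to $c$ on $BC_p$. By means of the unit map $\zz\to R$ we regard $1+uy$ as a unit of $k[u^{\pm1}]^0(\CP)$.

\begin{Le}\label{chern}
There are a generator $\langle c\rangle$ of $\pi_1\bE$ and a map $\theta\colon\Sigma\CP_+\to\bE$ with the following properties.
\begin{enumerate}
\item The restriction of $\theta$ to $\Sigma BC_{p+}$ is the action on $\langle c\rangle$.
\item We have $\theta(\beta^i)=\pm(i-1)!\,\ep_i$ for all $i\ge1$.
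\end{enumerate}
\end{Le}

\begin{proof}
By the additivity theorem, $\Sigma^2$ induces the identity on $K$-theory, naturally in the category. So an equivalence $f\colon X\to\Sigma^2X$ in a stable category $\cC$ defines a class $\langle f\rangle\in K_1(\cC)$. This class is natural for exact functors, and $\langle f\circ\alpha\rangle=\langle f\rangle+[\alpha]$ for an automorphism $\alpha$ of $X$.

Apply this to $c\colon\La\to\Sigma^2\La$ in $\cS=\cS(\La[C_p])$. The boundary map of Lemma~\ref{invert} sends $\langle c\rangle$ to the class of the cone of $u=c^{-1}$, up to sign. This class generates $K_0(k)$, so $\langle c\rangle$ generates $\pi_1\bE$.

The object $\mu^*\La$ of $\Fun(BC_p,\cS)$ is constant. The first Chern class of a character is primitive, so
\[
\mu^*c=c+y=c\cdot(1+uy),
\]
where $y$ is restricted to the parameter space $BC_p$. Hence the action of $BC_p$ on $\langle c\rangle$ is the sum of the constant map $\langle c\rangle$ and $[1+uy]$. Both summands are defined on $\Sigma\CP_+$, and we let $\theta$ be their sum. This proves 1.

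The constant summand kills $\beta^i$. The class $\beta^i$ is the restriction of the product map $(S^2)^i_+\to\CP_+$ to the top stable summand $S^{2i}$. The projector onto this summand is the alternating sum of the projections onto the subproducts $(S^2)^J$, $J\subseteq\{1,\dots,i\}$. The class $y$ pulls back to $y_1+\dots+y_i$ with $y_j^2=0$. So the composite of $\theta(\beta^i)$ with the collapse $(S^2)^i_+\to S^{2i}$ is $[f]$, where
\[
f=\prod_J\Big(1+u\sum_{j\in J}y_j\Big)^{(-1)^{i-|J|}}.
\]

We compute $f$ in the torsion free ring $\zz[u,y_1,\dots,y_i]/(y_j^2)$ by taking logarithms. The alternating sum over $J$ keeps only the monomials divisible by $y_1\cdots y_i$. Therefore
\[
\log f=\frac{(-1)^{i-1}}{i}\,i!\,u^iy_1\cdots y_i,\qquad f=1+(-1)^{i-1}(i-1)!\,u^iy_1\cdots y_i .
\]
Thus $[f]$ is the composite of $\pm(i-1)!\,\ep_i$ with the collapse. The collapse has a stable section, so 2 follows.
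\end{proof}

\subsection{The Image of $\sigma$ and the Extension Problem}

\begin{Th}\label{recip}
There is a unit $\vartheta\in\zz_p^\times$ such that for all $x\in\mathcal X$ and $i\ge1$
\[
\sigma(0,x(i))=\pm\vartheta\cdot v(x)\cdot(i-1)!\cdot\ep_i .
\]
The image of $\sigma\colon\pi_{2i+1}\bG_1\to\WW_i(k)$ is the subgroup $L$ generated by $(i-1)!\,\ep_i$. It has order $p$ for $i\le p$ and is zero for $i>p$.
\end{Th}

\begin{proof}
We begin in degree one. The objects $\La$ and $\La[\zeta]\simeq\Sigma\La$ of $\cS(\La[C_p])$ have endomorphism ring $k$, so principal units act on them as the identity. By (c), $\sigma\colon\pi_1\bG_1\to\pi_1\bE$ therefore factors through $(x_0,x_1)\mapsto v(x_1)$. It is surjective, because $K_0(\La[C_p];\zz_p)=\zz_p$ injects into $\pi_0\bG_1$. Hence $\sigma(x_0,x_1)=\vartheta\,v(x_1)\langle c\rangle$ for a unit $\vartheta$.

Now consider
\[
D=\sigma\circ a_x-\vartheta\,v(x)\,\theta\colon\Sigma\CP_+\to\bE .
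\]
By the first parts of Lemmas~\ref{soule} and \ref{chern}, its restriction to $\Sigma BC_{p+}$ is null. By (b), $D$ extends to an $H\zz$-linear map $\bar D\colon H\zz\wedge\Sigma\CP_+\to\bE$, which is null on $H\zz\wedge\Sigma BC_{p+}$. The map $H_{2i}(BC_p;\zz/p)\to H_{2i}(\CP;\zz/p)$ is onto. Passing to homotopy groups with $\zz/p$-coefficients, we find $\bar D(\gamma_i)\in p\,\WW_i(k)$. Thus
\[
D(\beta^i)=i!\,\bar D(\gamma_i)\in p\cdot i!\cdot\WW_i(k).
\]
The group $\WW_i(k)$ has exponent $p^s$, where $p^{s-1}\le i<p^s$, and $p^{s-1}$ divides $i!$. So $D(\beta^i)=0$. The second parts of the two lemmas now give the formula.

The sequence $(1-\zeta_n)$ lies in $\mathcal X$ and has valuation $1$, so the image of $\sigma$ contains $L$. For the other inclusion, note that classes induced from $K_{2i+1}(\La;\zz_p)=K_{2i+1}(F_0;\zz_p)$ come from $K(\La[C_p])$ and are killed by $\sigma$. They project onto the first factor of $\pi_{2i+1}\bG_1$. So it suffices to show that $\rho(z)=\sigma(0,z)$ lies in $L$ for every $z\in K_{2i+1}(F_1;\zz_p)$.

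By the formula, $\rho$ induces a map $\bar\rho\colon\Delta\to\WW_i(k)/L$, and we must show $\bar\rho=0$. For odd $p$ we have $\Delta=0$. Let $p=2$ and let $k'/k$ be the quadratic extension, with automorphism $\tau$. By Lemma~\ref{iwasawa} any $z\in\Delta$ is $\tr(z')$ for some $z'\in\Delta'$, and $z'+\tau z'=2z'=0$. The image of $\bar\rho(z)$ in $\WW_i(k')/L$ is $\bar\rho\,'(z'+\tau z')=0$. The map $\WW_i(k)/L\to\WW_i(k')/L$ is injective, so $\bar\rho(z)=0$.

The last assertion holds because $\ep_i$ has order $p$ by Proposition~\ref{tc}.
\end{proof}

\begin{Th}\label{split}
For $i\ge1$ the fiber sequence \eqref{fib} yields a split exact sequence
\[
0\to\WW_i(k)/L\to K_{2i}(W(k)[C_p];\zz_p)\to K_{2i}(F_0;\zz_p)\oplus K_{2i}(F_1;\zz_p)\to0 .
\]
\end{Th}

\begin{proof}
Exactness follows from (a), (c) and Theorem~\ref{recip}. Write $Q$ for the left term, $B$ for the right term and $\xi\in\Ext(B,Q)$ for the class of the extension. Choose $k'/k$ of degree $|B|$.

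The transfer maps the sequence for $k'$ to the sequence for $k$. By Lemma~\ref{iwasawa} it identifies $B'$ with $B$, so $\xi=\tr_*\xi'$. An element $\tau\in\Gal(k'/k)$ acts on the sequence for $k'$ and is the identity on $B'$, so $\tau_*\xi'=\xi'$. Let $\iota\colon Q\to Q'$ be induced by base change. Then $\iota\circ\tr=\sum_\tau\tau$, and hence
\[
\iota_*\xi=\sum_\tau\tau_*\xi'=|B|\cdot\xi'=0 .
\]

Each inclusion $W_s(k)\to W_s(k')$ has an additive retraction. So $\WW_i(k)\to\WW_i(k')$ has a retraction, and it fixes $L$. Therefore $\iota$ is split injective and $\xi=0$.
\end{proof}

\section{Applications}

We return to integral group rings and prove the remaining theorems of the introduction.

\subsection{The $K$-Groups of Integral Group Rings}

Let $p\,\|\,|G|$. By Proposition~\ref{phi}, $K_n(\zz G)_{(p)}\to\KH_n(\zz G)_{(p)}$ is bijective for $n\le1$. For $i\ge1$ there is an exact sequence
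\begin{multline}\label{seq}
0\to K_{2i+1}(\zz G)_{(p)}\to\KH_{2i+1}(\zz G)_{(p)}\xrightarrow{\ \partial\ }\cW_i(G,p)\\
\xrightarrow{\ j\ }K_{2i}(\zz G)_{(p)}\to\KH_{2i}(\zz G)_{(p)}\to0 .
\end{multline}

\begin{Th}\label{main}
Let $G$ be a finite group with $p\,\|\,|G|$ and let $i\ge1$. The image of $\partial$ is killed by $p$. If $i>p$, then $\partial=0$ and $j$ is split injective. So for $i>p$
\begin{align*}
K_{2i+1}(\zz G)_{(p)}&\cong\KH_{2i+1}(\zz G)_{(p)},\\
K_{2i}(\zz G)_{(p)}&\cong\KH_{2i}(\zz G)_{(p)}\oplus\cW_i(G,p).
\end{align*}
\end{Th}

\begin{proof}
We use the notation of Lemma~\ref{cent}. Let $M=\pi_{2i}\Phi(\zz_pZ)$, so that $\cW_i(G,p)=M^N$. Let $M_0$ be the kernel of $M\to K_{2i}(\zz_pZ;\zz_p)$. It is stable under $N$.

The ring $\zz_pZ$ is a product of matrix rings over the rings $W(k_j)[C_p]$. By Lemma~\ref{sing} and (a), the map $M\to K_{2i}(\zz_pZ;\zz_p)$ is the sum of the boundary maps of \eqref{fib} for these rings. So Theorems~\ref{recip} and \ref{split} show that $M_0$ is killed by $p$, that $M_0=0$ for $i>p$, and that $M/M_0\to K_{2i}(\zz_pZ;\zz_p)$ has a retraction.

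The group $N$ acts on $M$ through $N/Z$, which has order prime to $p$. Averaging over it is the last map in the composite
\[
r\colon K_{2i}(\zz G)_{(p)}\to K_{2i}(\zz_pG;\zz_p)\xrightarrow{\res}K_{2i}(\zz_pZ;\zz_p)\to M/M_0\to M^N/M_0^N .
\]
By construction $r\circ j$ is the projection $M^N\to M^N/M_0^N$. Hence the image of $\partial$, which is the kernel of $j$, lies in $M_0^N$. For $i>p$ the map $r$ is a retraction of $j$.
\end{proof}

\begin{Co}
Let $G$ have square-free order and let $i\ge1$ be larger than every prime divisor of $|G|$. Then $K_{2i+1}(\zz G)\cong\KH_{2i+1}(\zz G)$ and
\[
K_{2i}(\zz G)\cong\KH_{2i}(\zz G)\oplus\bigoplus_{p\mid|G|}\cW_i(G,p).
\]
\end{Co}

\begin{proof}
The homotopy of $\Phi(\zz G)$ is concentrated in even degrees, and $\pi_{2i}\Phi(\zz G)$ is the sum of the groups $\cW_i(G,p)$. The retractions $r$ for the primes dividing $|G|$ combine to a retraction of $\pi_{2i}\Phi(\zz G)\to K_{2i}(\zz G)$.
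\end{proof}

\begin{Th}\label{self}
Suppose that a Sylow $p$-subgroup $P$ of $G$ has order $p$ and that $Z_GP=P$. Put $e=[N_GP:P]$ and let $1\le i\le p$. Then
\[
K_{2i}(\zz G)_{(p)}\cong\KH_{2i}(\zz G)_{(p)}\oplus\WW_{\lfloor(i-1)/e\rfloor}(\ff_p).
\]
The subgroup $K_{2i+1}(\zz G)_{(p)}$ of $\KH_{2i+1}(\zz G)_{(p)}$ has index $p$ if $e$ divides $i$, and index $1$ otherwise.
\end{Th}

\begin{proof}
We keep the notation of the proof of Theorem~\ref{main}. Now $M=\WW_i(\ff_p)$ and $M^N=\WW_{\lfloor i/e\rfloor}(\ff_p)$, and $M_0$ is generated by $\ep_i$. By Proposition~\ref{tc}, $N$ acts on $\ep_i$ by $\chi^{\pm i}$. If $e\nmid i$, then $M_0^N=0$ and $\lfloor i/e\rfloor=\lfloor(i-1)/e\rfloor$, so we are done.

Let $e\mid i$. Then $M_0^N=M_0$, and $M^N/M_0\cong\WW_{i/e-1}(\ff_p)$ by part 4 of Proposition~\ref{tc}. It remains to show that $j(\ep_i)=0$. For then the kernel of $j$ is $M_0$, and $r$ splits off the image of $j$.

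First let $G=P$. The elements $1-\zeta_n$ are units of $\zz[1/p,\zeta_n]$. So Soul\'e's construction can be carried out over these rings \cite{So}. It gives a class in $K_{2i+1}(\zz[1/p,\zeta];\zz_p)=K_{2i+1}(\zz[\zeta];\zz_p)$ which maps to $x(i)$ for $x=(1-\zeta_n)$. Push this class into $K_{2i+1}(\cD(\zz P);\zz_p)$. Since $\cS(\zz P)\simeq\cS(\zz_pP)$, Theorem~\ref{recip} shows that $\sigma$ sends it to a unit multiple of $\ep_i$.

By \eqref{fib}, $\ep_i$ therefore maps to zero in $K_{2i}(\zz P;\zz_p)$. The group $K_{2i}(\zz P)$ is finitely generated \cite{Ku}, so its $p$-torsion injects into the completion. Thus $j(\ep_i)=0$.

In general it follows that $\ind_P^G(\ep_i)$ lies in the kernel of $j$. By Lemma~\ref{cent} this element is $e\cdot\ep_i\in M^N$, and $e$ is prime to $p$.
\end{proof}

For $G=C_p$ we have $e=1$, and the homotopy groups of $\Phi(\zz G)$ are finite $p$-groups. So \eqref{seq} and the retraction $r$ exist before localization. Theorems~\ref{main} and \ref{self} then give the first theorem of the introduction.

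\subsection{Nil-Groups and the Relative Assembly Map}

\begin{Th}\label{nil}
Let $p\,\|\,|G|$ and let $e$ be the minimum of the numbers $e_p(h)$ for $(h)\in\cC_p(G)$. For $q\in\zz$ let $s$ be the number of integers $r\ge0$ with $2ep^r\le q$. Then
\[
\NK_q(\zz G)_{(p)}\cong\bigoplus_{\mathbb N}\big(\zz/p\oplus\zz/p^2\oplus\cdots\oplus\zz/p^s\big).
\]
\end{Th}

\begin{proof}
Put $i=\lfloor q/2\rfloor$, so that $s=s(e,i)$. Proposition~\ref{phi} writes the group as a countable sum of cyclic groups $\zz/p^{s(n,i)}$ with $n\ge e$. These have order at most $p^s$. Conversely, choose $h$ with $e_p(h)=e$ and let $0\le l<s$. Each of the infinitely many pairs $(n,a)=(ep^l,a)$ with $p\nmid a$ contributes a summand $\zz/p^{s-l}$.
\end{proof}

\begin{Co}
Let $G$ have square-free order and let $V=G\times\zz$. The cokernel of the relative assembly map
\[
H_q^V(E_{\mathcal Fin}(V);\mathbf K_\zz)\to H_q^V(E_{\mathcal{VC}yc}(V);\mathbf K_\zz)=K_q(\zz V)
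\]
is isomorphic to the sum, over the primes $p$ dividing $|G|$, of the groups in Theorem~\ref{nil}. The group $K_q(\zz V)$ is the direct sum of this cokernel, $K_q(\zz G)$ and $K_{q-1}(\zz G)$.
\end{Co}

\begin{proof}
The real line is a model for $E_{\mathcal Fin}(V)$. So the map is the inclusion of the summand $K_q(\zz G)\oplus K_{q-1}(\zz G)$ in the Bass-Heller-Swan decomposition. Its complement consists of two copies of $\NK_q(\zz G)$. By Theorem~\ref{nil}, two copies are isomorphic to one.
\end{proof}

\end{document}
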